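\documentclass[11pt,a4paper]{article}
\usepackage[margin=2cm]{geometry}
\usepackage[shortlabels]{enumitem}
\setlist{noitemsep}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newcommand{\ii}{{\rm i}}
\newcommand{\dd}{{\rm d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\EE}{\mathscr{E}}
\newcommand{\Yf}{\mathscr{Y}}
\newcommand{\Hf}{\mathfrak{H}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Zc}{\mathcal{Z}}
\newcommand{\Ab}{\overline{A}}
\DeclareMathOperator{\WF}{WF}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
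\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\begin{document}

\title{Existence of Hadamard states for decomposable Green-hyperbolic operators and linear gauge theories}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fewster has extended the Hadamard condition to linear quantum fields governed by decomposable Green-hyperbolic operators, but the existence of such states has been known only for particular families. This paper determines when they exist. A decomposable fermionic theory has a pure quasifree Hadamard state as soon as it has any state. A decomposable bosonic theory has one if and only if the positive frequency part of its commutator obeys a G{\aa}rding inequality with a remainder of finite order.

The method extends to linear gauge theories whose gauge generator has finite type, for which existence is decided by the signature of the fibre metric. In particular, gravity linearised about any globally hyperbolic Einstein spacetime, and Yang--Mills theory linearised about any solution on any globally hyperbolic spacetime, have pure gauge-invariant Hadamard states. Nothing is assumed about the topology of the background or its behaviour at infinity. We also show that selective measurements preserve the Hadamard condition, extending Fewster's theorem on nonselective measurements.
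\end{abstract}

\section{Introduction}\label{sec:intro}

A quantum field on a general curved spacetime has no vacuum. Its place is taken by the class of Hadamard states, whose two-point functions have the short-distance structure needed for renormalisation. Following Radzikowski~\cite{Rad}, this structure is expressed by a condition on the wavefront set. A basic question about any linear field theory is whether the class is nonempty. For the Klein--Gordon field this was settled by Fulling, Narcowich and Wald~\cite{FNW}, who deformed the spacetime to an ultrastatic one.

Fewster~\cite{F} has developed the Hadamard condition for a large class of Green-hyperbolic operators~\cite{Baer}. Let $\Vc^+\subset T^*M\setminus 0$ be a closed conic set disjoint from $\Vc^-=-\Vc^+$. An operator $P$ is \emph{$\Vc^\pm$-decomposable} if its advanced-minus-retarded Green operator $E$ obeys
\begin{equation}\label{eq:decomp}
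\WF(E)\subset(\Vc^+\times\Vc^-)\cup(\Vc^-\times\Vc^+),
\end{equation}
and a state is \emph{$\Vc^+$-Hadamard} if the wavefront set of its two-point function lies in $\Vc^+\times\Vc^-$. Many familiar properties are proved in~\cite{F} at this level of generality. Existence, however, is obtained only in three cases: normally hyperbolic operators with positive definite fibre metric and Dirac-type operators of definite type, using~\cite{IS,FS}, and the Proca field, using~\cite{MMV}. Some coupled Proca theories were added in~\cite{FK}. These constructions use the principal symbol of the equation or a deformation to a solvable model, and neither is available for a general decomposable operator.

Less is known for theories with gauge freedom, whose treatment is proposed in~\cite{F} as a further direction. Here the fibre metric is indefinite, and positivity, gauge invariance and the Hadamard condition must be achieved together. Murro and Schmid~\cite{MS} have treated Maxwell theory on all globally hyperbolic spacetimes. For linearised Yang--Mills theory, there are results under topological restrictions for the zero background~\cite{Hol} and for spatially compact backgrounds~\cite{GW}, and on all globally hyperbolic spacetimes for flat background connections~\cite{CMSS}. For linearised gravity, the construction of~\cite{GMW} gives positivity and gauge invariance up to smooth errors. States have been obtained by G\'erard~\cite{Ger} when the Cauchy surfaces are compact, and by G\'erard, Molodyk and Wrochna~\cite{GMoW} on asymptotically flat spacetimes. The case of an arbitrary background is recorded as open in~\cite{CMSS}.

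This paper has two aims. The first is to replace the existence theorems of~\cite{F} by necessary and sufficient conditions covering all decomposable operators. For fermions, the only condition is positivity of the anticommutator, without which there are no states at all (Theorem~\ref{thm:fermi}). For bosons, it is a G{\aa}rding inequality, whose remainder may be of finite order even though the Hadamard condition involves all orders (Theorem~\ref{thm:bose}). In both cases the state can be chosen pure and quasifree.

The second aim is to do the same for gauge theories. Theorem~\ref{thm:gauge} shows that a gauge system of finite type has Hadamard states exactly when the number of negative directions of its fibre metric equals the number of gauge parameters. This gives existence for linearised gravity and Yang--Mills theory on all globally hyperbolic backgrounds (Theorem~\ref{thm:examples}).

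The common mechanism is as follows. Starting from a two-point function that is correct modulo smooth kernels, we add a large smooth positive kernel, paying no attention to the field equation or to gauge invariance. We then use the result as a Hilbert space inner product and pass to a spectral part of it. This step restores the field equation and gauge invariance exactly. It also preserves the wavefront set condition, because the new two-point function is dominated by the old one. No infrared estimates are needed.

Several ingredients come from earlier work. Domination of smooth kernels is due to Fewster and Strohmaier~\cite{FS}, who also correct the anticommutator of a Dirac field by an operator square root. The bosonic spectral construction is the classical purification of a quasifree state~\cite{MV,AS,Verch}. The use of a projection onto constrained data follows the complete gauge fixing of~\cite{Ger,MS}. Our projection, however, preserves compact supports and does not need to remove the residual gauge freedom. It rests on compactly supported solutions of underdetermined equations, as studied in~\cite{Delay,IMOT}.

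A similar domination argument strengthens the measurement theorem of~\cite{F}, which states that nonselective state updates in the framework of~\cite{FV} preserve the Hadamard condition. The selective case is raised in~\cite{F} and described as unknown in~\cite{FeKe}. Corollary~\ref{cor:selective} shows that it holds for every outcome of nonzero probability.

Section~\ref{sec:prelim} collects notation and basic facts. The existence theorems for decomposable operators are proved in Section~\ref{sec:existence}, and those for gauge theories in Section~\ref{sec:gauge}. Measurements are discussed in Section~\ref{sec:measure}, and Yang--Mills theory and gravity in Section~\ref{sec:examples}. Section~\ref{sec:conc} concludes, and two lemmas used in Section~\ref{sec:gauge} are proved in the appendices.

\section{Preliminaries}\label{sec:prelim}

\paragraph{General conventions}
We follow~\cite{F}. The spacetime $M$ is globally hyperbolic, with dimension $n\ge2$, signature ${+}{-}\cdots{-}$ and finitely many components. A hermitian vector bundle $B$ carries a nondegenerate, possibly indefinite, fibre metric, antilinear in its first slot, and a compatible conjugation $\Cc$. The integrated metric is written $(f,h)$, and $T^\dagger$ denotes a formal adjoint. We put $\overline T=\Cc T\Cc$ and call $T$ real if $\overline T=T$. The smooth and distributional sections with compact support are denoted $\DD(B)$ and $\EE'(B)$, or simply $\DD$ and $\EE'$.

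Symbols and wavefront sets refer to the correspondence $k\leftrightarrow\ii\partial$, so that ${\rm e}^{-\ii t}$ has positive frequency. The future- and past-directed nonzero null covectors form the cones $\Nc^\pm$. Pseudodifferential operators are classical and properly supported.

\paragraph{Forms}
A \emph{form} is a separately continuous sesquilinear form $a$ on $\DD$, and we write $a[f]=a(f,f)$. Its kernel is the distribution $f\otimes h\mapsto a(\Cc f,h)$, whose wavefront set is denoted $\WF(a)$. We call $a$ \emph{smooth} if its kernel is smooth, and write $a\equiv b$ if $a-b$ is smooth. The transpose and pullback are
\begin{equation}
a^t(f,h)=a(\Cc h,\Cc f),\qquad (T^*a)(f,h)=a(Tf,Th),
\end{equation}
so that $(T^*a)^t=\overline T^*a^t$. The \emph{radical} of a hermitian form $a$ is $\{f:a(\cdot,f)=0\}$. Positivity means $a[f]\ge0$ for all $f$.

Given $\Vc^\pm$, let $\Fc^\pm$ be the space of forms with $\WF(a)\subset\Vc_0^\pm\times\Vc_0^\mp$, where the subscript indicates that the zero section is adjoined. Transposition exchanges $\Fc^+$ and $\Fc^-$, and their intersection consists of the smooth forms.

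\begin{lemma}\label{lem:dom}
(a) For every smooth hermitian form $k$ there is a smooth form $m=m^t$ with $m\ge\pm k$.

(b) If $0\le a\le b$ and $b\in\Fc^\pm$, then $a\in\Fc^\pm$.
\end{lemma}
\begin{proof}
(a) By Lemma~6 of~\cite{FS}, every smooth hermitian form is bounded above by a smooth positive form. Take such bounds for $k$ and $-k$, and add them and their transposes.

(b) A positive form can be written $a=\langle\iota_a\,\cdot\,,\iota_a\,\cdot\,\rangle$ with a Hilbert space valued distribution $\iota_a$. Then $a\in\Fc^\pm$ if and only if $\WF(\iota_a)\subset\Vc^\mp$; see~\cite{SVW}, or Lemma~5.8 and the proof of Theorem~5.9 in~\cite{F}. This is a decay condition on $\|\iota_a(\cdot)\|$, so it passes from $b$ to $a$.
\end{proof}

\paragraph{Quantised fields}
Let $P$ be a real formally hermitian Green-hyperbolic operator (RFHGHO) on $B$. Then $E$ is real, $E^\dagger=-E$ and $\ker E=P\DD$. Fix a smooth real function $\chi$, equal to $1$ to the past of a Cauchy slab and to $0$ to its future. By Theorem~3.1 of~\cite{F}, the map $L=[P,\chi]E$ on $\DD$ obeys
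\begin{equation}\label{eq:L}
LP=0,\qquad (L-1)\DD\subset P\DD .
\end{equation}

A fermionic RFHGHO also carries a bundle isomorphism $R=R^\dagger=-\overline R$ commuting with $P$. As in Section~4.1 of~\cite{F}, $B$ is taken to be the orthogonal sum of the positive and negative spectral subbundles of $R$. These are preserved by $P$ and exchanged by $\Cc$. This splitting will be used only to obtain purity.

Put $\eta=1$ for fermions, and $\eta=-1$ and $R=1$ for bosons. The hermitian form
\begin{equation}
q(f,h)=\ii(f,ERh)
\end{equation}
obeys $q^t=\eta q$ and has radical $P\DD$. The field algebra is the unital $*$-algebra with generators $\Phi(f)$, linear in $f\in\DD$, and relations
\begin{equation}\label{eq:relations}
\Phi(f)^*=\Phi(\Cc f),\qquad\Phi(Pf)=0,\qquad \Phi(f)^*\Phi(h)+\eta\,\Phi(h)\Phi(f)^*=q(f,h)1.
\end{equation}
A state $\omega$ with distributional $l$-point functions for all $l$ has a two-point form $w(f,h)=\omega(\Phi(f)^*\Phi(h))$, which satisfies
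\begin{equation}\label{eq:twopt}
w\ge0,\qquad w(\cdot,P\,\cdot)=0,\qquad w+\eta w^t=q .
\end{equation}
It is $\Vc^+$-Hadamard if $\WF(w)\subset\Vc^+\times\Vc^-$. Conversely, any form obeying~\eqref{eq:twopt} defines a quasifree state.

We call a positive form $w$ \emph{pure} if it is represented by an orthogonal projection on the Hilbert space determined by $w+w^t$. The corresponding quasifree state is then a Fock state, and is pure on the Weyl or CAR algebra~\cite{MV,AS,Araki}.

\paragraph{Frequency splitting}
A continuous linear map between spaces of test sections is \emph{admissible} if it extends continuously to the corresponding spaces $\EE'$. Its \emph{range} will mean the range of this extension. A form is smooth exactly when it extends to a separately continuous form on $\EE'\times\EE'$, so admissible pullbacks of smooth forms are smooth. By the closed graph theorem, a continuous map $S:\EE'\to\DD'$ with smooth values is continuous into $\Gamma^\infty$. For such $S$, and admissible $T$, the form $(T\cdot,S\cdot)$ is therefore smooth.

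Now let $P$ be $\Vc^\pm$-decomposable, and set
\begin{equation}
\EE'_\pm=\{f\in\EE':\WF(f)\cap\Vc^\mp=\emptyset\},\qquad \EE'_0=\EE'_+\cap\EE'_- .
\end{equation}
The operator $E$ extends to $\EE'$. By~\eqref{eq:decomp} and Theorem~8.2.13 of~\cite{H1}, we have $\WF(Ef)\subset\Vc^\pm$ for $f\in\EE'_\pm$, so $Ef$ is smooth for $f\in\EE'_0$. An admissible map $T$ \emph{preserves frequency} if $T\EE'_\pm\subset\EE'_\pm$. Examples are $L$, pseudodifferential operators, admissible maps with smooth values, and their sums and compositions.

Choose a pseudodifferential operator $A$ of order zero that is microlocally $1$ near $\Vc^+$ and $0$ near $\Vc^-$. Replacing it by $\frac12(A+1-\Ab)$, we may assume $A+\Ab=1$. The ranges of $A$ and $\Ab$ lie in $\EE'_+$ and $\EE'_-$ respectively. The \emph{positive frequency part} of $q$ is
\begin{equation}
q^+=A^*q .
\end{equation}

\begin{lemma}\label{lem:split}
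\begin{enumerate}[(a)]
\item For admissible $T$ and $T'$, the form $q(T\cdot,T'\cdot)$ is smooth if either map has range in $\EE'_0$, or if one has range in $\EE'_+$ and the other in $\EE'_-$.
\item If $T$ is real and preserves frequency, then
\begin{equation}
T^*q^+\in\Fc^+,\qquad T^*q^++\eta(T^*q^+)^t\equiv T^*q,\qquad T^*q^+\equiv(TA)^*q .
\end{equation}
\item If $w\in\Fc^+$ and $w+\eta w^t=q$, then $w\equiv q^+$ and $\WF(w)=\WF(q)\cap(\Vc^+\times\Vc^-)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) If $T'$ has range in $\EE'_0$, then $ERT'$ has smooth values. The same case for $T$ follows by hermiticity. If the ranges of $T$ and $T'$ lie in $\EE'_+$ and $\EE'_-$, then $\Ab T$ has range in $\EE'_0$, so $T$ may be replaced by $AT$. The result follows because $A^\dagger ERT'$ has smooth values.

(b) Let $Q$ be any pseudodifferential operator with microsupport disjoint from $\Vc^+$. Then $ATQ$ has range in $\EE'_0$, so $(T^*q^+)(Q\cdot,\cdot)$ and $(T^*q^+)(\cdot,Q\cdot)$ are smooth. As $Q$ may be elliptic at any given point outside $\Vc^+$, this gives $T^*q^+\in\Fc^+$. Next, (a) gives
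\begin{equation}\label{eq:qsplit}
q\equiv A^*q+\Ab^*q=q^++\eta(q^+)^t,
\end{equation}
which we pull back by $T$. Finally, $AT-TA=AT\Ab-\Ab TA$ has range in $\EE'_0$, so $(AT)^*q\equiv(TA)^*q$.

(c) The form $w-q^+\equiv-\eta(w-q^+)^t$ lies in both $\Fc^+$ and $\Fc^-$. The sets $\WF(w)$ and $\WF(w^t)$ are disjoint, so their union is $\WF(q)$.
\end{proof}

\section{Existence of Hadamard states}\label{sec:existence}

\subsection{From approximate to exact two-point functions}

The following result makes no reference to a field equation. This will allow it to be applied to gauge theories without change.

\begin{thm}\label{thm:exact}
Let $\eta=\pm1$, and let $q$ be any hermitian form with $q^t=\eta q$, assumed positive if $\eta=1$. Suppose that $a\in\Fc^+$ is positive and $a+\eta a^t\equiv q$. Then there is a positive form $w\equiv a$ that vanishes on the radical of $q$ and satisfies $w+\eta w^t=q$.

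The form $w$ can be chosen pure if $\eta=-1$. The same holds for $\eta=1$ if there is a bundle map $\tau$ with $\tau^2=1$, $\overline\tau=-\tau$ and $\tau^*q=q$.
\end{thm}
\begin{proof}
The form $k=q-a-\eta a^t$ is smooth and hermitian, with $k^t=\eta k$. Take $m$ from Lemma~\ref{lem:dom}(a) and put
\begin{equation}
w_1=a+\tfrac12(m+k),\qquad\mu=w_1+w_1^t .
\end{equation}
Then $w_1$ is positive and lies in $\Fc^+$. Let $\iota:\DD\to\Hf$ be the map into the Hilbert space determined by $\mu$. As $\mu^t=\mu$, the map $\Cc$ induces a conjugation on $\Hf$. If a hermitian form is represented by a bounded operator $S$ on $\Hf$, its transpose is represented by $\Cc S\Cc$.

It suffices to construct $w$ in $\Fc^+$. For then $w-a\equiv-\eta(w-a)^t$ lies in $\Fc^+\cap\Fc^-$, so $w\equiv a$.

\emph{The case $\eta=-1$.} Here $w_1-w_1^t=q$, so $-\mu\le q\le\mu$. Thus $q$ is represented by a self-adjoint $X$ with $\|X\|\le1$ and $\Cc X\Cc=-X$, and $w_1$ is represented by $\frac12(1+X)$. Write $X=X_+-X_-$ for the decomposition into positive and negative parts, and define
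\begin{equation}
w(f,h)=\langle\iota f,X_+\iota h\rangle .
\end{equation}
Since $\Cc X_+\Cc=X_-$, we have $w-w^t=q$. Since $\max(x,0)\le\frac12(1+x)$ on $[-1,1]$, we have $0\le w\le w_1$, and Lemma~\ref{lem:dom}(b) gives $w\in\Fc^+$. If $h$ lies in the radical of $q$, then $X\iota h=0$ and hence $X_+\iota h=0$. Finally, $|X|^{1/2}\iota$ identifies the Hilbert space of $w+w^t$ with $(\ker X)^\perp$. There $w$ is represented by the projection $1_{(0,1]}(X)$, so it is pure.

\emph{The case $\eta=1$.} Here $\mu=q+m$. Let $Q$ and $S$ represent $q$ and $w_1$. Both lie between $0$ and $1$, with $\Cc Q\Cc=Q$ and $\Cc S\Cc=1-S$, and $1-Q$ represents $m$. Define
\begin{equation}
w_2(f,h)=\langle Q^{1/2}\iota f,SQ^{1/2}\iota h\rangle .
\end{equation}
Then $w_2\ge0$ and $w_2+w_2^t=q$. In particular $w_2\le q$, so $w_2$ vanishes on the radical of $q$. As $(1-\sqrt x)^2\le1-x$ on $[0,1]$,
\begin{equation}
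w_2[f]\le2\|S^{1/2}\iota f\|^2+2\|(1-Q^{1/2})\iota f\|^2\le2w_1[f]+2m[f].
\end{equation}
Therefore $w_2\in\Fc^+$, and we may take $w=w_2$.

If $\tau$ is given, then $w_3=\frac12(w_2+\tau^*w_2)$ has the same properties as $w_2$. On the Hilbert space of $q$, it is represented by an operator $S_3$ that commutes with the unitary involution $\tau$ and obeys $\Cc S_3\Cc=1-S_3$. The projection
\begin{equation}
S_4=1_{(1/2,1]}(S_3)+\tfrac12(1+\tau)1_{\{1/2\}}(S_3)
\end{equation}
satisfies $\Cc S_4\Cc=1-S_4$ and $S_4\le2S_3$. The form $w$ that it represents is pure, obeys $w+w^t=q$, and lies in $\Fc^+$ because $0\le w\le2w_3$.
\end{proof}

\subsection{Fermionic theories}

A fermionic RFHGHO has \emph{definite type} if $q\ge0$. The next theorem extends the existence statement in Theorem~5.7 of~\cite{F} from Dirac-type operators to all decomposable ones. Decomposability cannot be dropped, since it follows from~\eqref{eq:twopt} and the Hadamard condition.

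\begin{thm}\label{thm:fermi}
For a $\Vc^\pm$-decomposable fermionic RFHGHO, the following are equivalent:
\begin{enumerate}[(a)]
\item the field algebra has a state;
\item the operator has definite type;
\item the field algebra has a pure quasifree $\Vc^+$-Hadamard state.
\end{enumerate}
\end{thm}
\begin{proof}
Clearly (c) implies (a), and (a) implies (b) by~\eqref{eq:relations}. If (b) holds, then $q^+=A^*q$ is positive. By Lemma~\ref{lem:split}(b) with $T=1$, Theorem~\ref{thm:exact} applies to $a=q^+$, with $\tau$ equal to $\pm1$ on the spectral subbundles of $R$. The resulting form obeys~\eqref{eq:twopt} and is Hadamard by Lemma~\ref{lem:split}(c).
\end{proof}

\subsection{Bosonic theories}

Let $P$ be a $\Vc^\pm$-decomposable RFHGHO, quantised as a bosonic field. Fix a locally finite smooth partition of unity $(\theta_j)_{j\ge1}$. We require each $\theta_j$ to have compact support in a coordinate cube $(0,2\pi)^n$ on which $B$ has a real frame. Define Sobolev seminorms using Fourier coefficients,
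\begin{equation}
\|f\|_{j,s}^2=\sum_\alpha\sum_{\nu\in\ZZ^n}(1+|\nu|^2)^s\,\big|\widehat{\theta_jf^\alpha}(\nu)\big|^2 ,
\end{equation}
where $\alpha$ labels frame components. Distributions have finite order locally, so there are integers $d_j\ge0$ such that $|q^+[g]|\le C_j\|g\|_{C^{d_j}}^2$ for $g$ supported in $\supp\theta_j$. Fix any numbers
\begin{equation}\label{eq:sj}
s_j>d_j+\ord P+n/2 .
\end{equation}

\begin{thm}\label{thm:bose}
The following are equivalent:
\begin{enumerate}[(a)]
\item the field algebra has a $\Vc^+$-Hadamard state;
\item there are constants $c_j\ge0$ such that
\begin{equation}\label{eq:Garding}
\ii(Af,EAf)\ge-\sum_jc_j\|f\|_{j,-s_j}^2,\qquad f\in\DD;
\end{equation}
\item $q^+\equiv a$ for some positive form $a$;
\item the field algebra has a pure quasifree $\Vc^+$-Hadamard state.
\end{enumerate}
\end{thm}
\begin{proof}
Evidently (d) implies (a). Theorem~\ref{thm:exact} and Lemma~\ref{lem:split} show that (c) implies (d).

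Suppose (a) holds. By Lemma~\ref{lem:split}(c), $q^+\ge-k$ for a smooth hermitian $k$. For $i\le j$ there are constants $C_{ij}$ with
\begin{equation}
|k(\theta_if,\theta_jf)|\le C_{ij}\|f\|_{i,-s_i}\|f\|_{j,-s_j}\le2^{-j}\|f\|^2_{i,-s_i}+2^jC_{ij}^2\|f\|_{j,-s_j}^2 .
\end{equation}
Summing gives (b).

It remains to deduce (c) from (b). Let $r=r^t$ be the positive form with $r[f]=\sum_jc_j\|f\|_{j,-s_j}^2$. Then $q^++r$ and $(q^+)^t+r$ are positive. Choose a smooth $m=m^t$ with $m\ge\pm(q-q^++(q^+)^t)$, and put
\begin{equation}
\mu_0=q^++(q^+)^t+m,\qquad\mu=\mu_0+2r .
\end{equation}
Then $\mu\ge\pm q$, so $\mu\ge0$ and $|q(g,h)|^2\le\mu[g]\mu[h]$.

Write $r[f]=\sum_\kappa\gamma_\kappa|(e_\kappa,f)|^2$, where $\kappa=(j,\alpha,\nu)$ and $\gamma_\kappa=c_j(1+|\nu|^2)^{-s_j}$. The section $e_\kappa$ is supported in $\supp\theta_j$, and its $C^l$ norm is $O((1+|\nu|)^l)$. With $g_\kappa=[P,\chi]^\dagger e_\kappa$, equation~\eqref{eq:L} gives
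\begin{equation}
|(e_\kappa,Lf)|^2=|q(g_\kappa,f)|^2=|q(g_\kappa,Lf)|^2\le\mu[g_\kappa]\,\mu[Lf].
\end{equation}
For fixed $j$ we have $\mu[g_\kappa]=O((1+|\nu|)^{2d_j+2\ord P})$, so $\sum_{\alpha,\nu}\gamma_\kappa\mu[g_\kappa]$ converges by~\eqref{eq:sj}. We can therefore select finitely many $\kappa$ for each $j$ so that the sum of $\gamma_\kappa\mu[g_\kappa]$ over all the remaining $\kappa$ is at most $\frac14$. The selected terms of $r$ add up to a smooth form $r_0$, and $r[Lf]\le r_0[Lf]+\frac14\mu[Lf]$. Hence
\begin{equation}
0\le\tfrac12\mu[Lf]\le(\mu_0+2r_0)[Lf],
\end{equation}
and $a=(LA)^*(\mu_0+2r_0)$ is positive. By~\eqref{eq:qsplit}, $\mu_0\equiv q-2\Ab^*q$. Since $L^*q=q$ and $\Ab LA$ has range in $\EE'_0$, we conclude that $a\equiv q^+$.
\end{proof}

Some condition beyond decomposability is needed. If $P\oplus(-P)$ has a Hadamard state, then both $q^+$ and $-q^+$ are positive modulo smooth forms. Lemma~\ref{lem:dom}(b) then forces $q^+$, and hence $E$, to be smooth.

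\section{Theories with gauge freedom}\label{sec:gauge}

\subsection{Gauge systems and Hadamard covariances}

We use the framework of Hack and Schenkel~\cite{HS}, in the form given in~\cite{GW}, and add a condition on the gauge generator.

\begin{defn}\label{def:gauge}
A \emph{gauge system} consists of hermitian vector bundles $B_0$, $B_1$ and real differential operators $P=P^\dagger$ on $B_1$ and $K:\Gamma^\infty(B_0)\to\Gamma^\infty(B_1)$. We require that $K$ is of first order, that $PK=0$, and that
\begin{equation}
D_0=K^\dagger K,\qquad D_1=P+KK^\dagger
\end{equation}
are normally hyperbolic. The system has \emph{finite type} if the principal symbol $\sigma_K(x,k)$ is injective for $k\ne0$, and there are a vector bundle $W$ with connection $\nabla^W$ and differential operators $S,S',S''$ such that $S$ maps sections of $B_0$ to sections of $W$ and
\begin{equation}\label{eq:prolong}
S'S=1,\qquad\nabla^WS=S''K .
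\end{equation}
\end{defn}

Each $D_j$ is an $\Nc^\pm$-decomposable RFHGHO (Theorem~5.3 of~\cite{F}). We denote its associated operators by $E_j$ and $L_j$, and take $\Vc^\pm=\Nc^\pm$ and $q=\ii(\cdot,E_1\cdot)$ throughout this section. From $D_1K=KD_0$ one has $E_1K=KE_0$ and $K^\dagger E_1=E_0K^\dagger$. Define
\begin{equation}
\Oc=\{f\in\DD(B_1):K^\dagger f=0\},\qquad\Zc=\{f\in\DD(B_1):K^\dagger f\in D_0\DD(B_0)\}.
\end{equation}
Then $\Zc=\Oc+K\DD(B_0)$, and
\begin{equation}\label{eq:null}
q(f,Kg)=\ii(K^\dagger f,E_0g)=0,\qquad f\in\Zc,\quad g\in\DD(B_0).
\end{equation}
The algebra of gauge-invariant observables has generators $\Phi(f)$, $f\in\Oc$, subject to~\eqref{eq:relations} with $\eta=-1$. The following definition is that of~\cite{GW,Ger} for a hermitian field, with the strong form of gauge invariance.

\begin{defn}\label{def:cov}
A \emph{Hadamard covariance} is a hermitian form $\lambda=(\cdot,\Lambda\,\cdot)$ on $\DD(B_1)$ such that
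\begin{enumerate}[H1]
\item $D_1\Lambda=0=\Lambda D_1$ and $\lambda-\lambda^t=q$;
\item for each $g\in\DD(B_0)$, $\Lambda Kg=K\xi$ for a smooth solution of $D_0\xi=0$;
\item $\lambda$ is positive on $\Oc$;
\item $\WF(\lambda)\subset\Nc^+\times\Nc^-$.
\end{enumerate}
\end{defn}

By H2, $\lambda(f,Kg)=0$ for $f\in\Zc$. It follows that $\lambda$ is positive on $\Zc$ and vanishes on $\Oc\times P\DD(B_1)$. Its restriction to $\Oc$ therefore defines a quasifree state on the algebra of observables.

\begin{thm}\label{thm:gauge}
A gauge system of finite type has a Hadamard covariance if and only if, at every point, the fibre metric of $B_1$ has exactly $\rk B_0$ negative directions. In that case, the covariance can be chosen so that the state on the observables is pure.
\end{thm}

For $B_0=0$ this recovers the existence statement in Theorem~5.3 of~\cite{F}, together with its converse. The rest of the section proves the theorem, and finite type is assumed throughout.

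\subsection{A projection onto the constraint}

The first lemma is proved in Appendix~\ref{app:G}.

\begin{lemma}\label{lem:G}
There is a real frequency preserving map $G:\DD(B_0)\to\DD(B_1)$ with $K^\dagger GK^\dagger=K^\dagger$.
\end{lemma}

Define a real frequency preserving map on $\DD(B_1)$ by
\begin{equation}
\Pi=L_1-GL_0K^\dagger .
\end{equation}

\begin{lemma}\label{lem:Pi}
One has $\Pi D_1=0$, $\Pi\DD(B_1)\subset\Zc$, and $\Pi f=L_1f$ for $f\in\Zc$. The form $\Pi^*q$ agrees with $q$ on $\Zc$, and its radical contains $D_1\DD(B_1)$, $K\DD(B_0)$ and $(1-\Pi)\DD(B_1)$.
\end{lemma}
\begin{proof}
The first and third statements follow from $L_jD_j=0$ and $K^\dagger D_1=D_0K^\dagger$. For any $f\in\DD(B_1)$, equation~\eqref{eq:L} shows that $L_0K^\dagger f$ and $K^\dagger L_1f$ both lie in $K^\dagger f+D_0\DD(B_0)$. This set is contained in $K^\dagger\DD(B_1)$, on which $K^\dagger G$ is the identity. Hence
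\begin{equation}
K^\dagger\Pi f=K^\dagger L_1f-L_0K^\dagger f\in D_0\DD(B_0),
\end{equation}
that is, $\Pi f\in\Zc$. As $L_1$ does not change the value of $q$, the forms $\Pi^*q$ and $q$ agree on $\Zc$. Next, $q(\Pi f,\Pi Kg)=q(\Pi f,Kg)=0$ by~\eqref{eq:null}. Finally, $\Pi(1-\Pi)f=(1-L_1)\Pi f\in D_1\DD(B_1)$.
\end{proof}

\subsection{Positivity modulo smooth forms}

Write $M=\RR\times\Sigma$ as in~\cite{BS}, and let $\rho$ denote restriction to the spacelike Cauchy surface $\Sigma=\{t=0\}$. For nonzero $k\in T_x^*\Sigma$, let $\hat k\in\Nc^+$ be the covector that restricts to $k$. The next lemma is a version of the usual factorisation of wave operators (cf.~\cite{Junker,GW}), and is proved in Appendix~\ref{app:Cauchy}.

\begin{lemma}\label{lem:Cauchy}
Let $D$ be a normally hyperbolic RFHGHO on $B$, with associated $E$ and $q$. Then $\rho E$ is admissible, and the following hold.
\begin{enumerate}[(a)]
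\item For each first order differential operator $Q$ there is a first order pseudodifferential operator $Q_\Sigma$ on $\Sigma$, with principal symbol $\sigma_Q(x,\hat k)$, such that $\rho QEf-Q_\Sigma\rho Ef$ is smooth for all $f\in\EE'_+$.
\item There is an admissible map $Y:\DD(B|_\Sigma)\to\DD(B)$, with range in $\EE'_+$, such that $\rho EY-1$ has smooth values.
\item There is a formally hermitian pseudodifferential operator $C$ on $\Sigma$, with principal symbol $2|k|\,\id$, such that $T^*q\equiv(\rho ET\,\cdot\,,C\rho ET\,\cdot\,)_\Sigma$ for every admissible $T$ with range in $\EE'_+$.
\end{enumerate}
\end{lemma}

We write $Y_j$ for the map in (b) associated with $D_j$, and $C$ for the operator in (c) associated with $D_1$. Choose an orthogonal splitting $B_1|_\Sigma=B^+\oplus B^-$ into positive and negative definite subbundles, with projections $p_\pm$. The range of $\sigma_K(x,\hat k)$ is isotropic, because $K^\dagger K$ has vanishing principal symbol on null covectors. It therefore meets $B^+$ trivially, so
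\begin{equation}\label{eq:inj}
p_-\sigma_K(x,\hat k)\ \text{is injective.}
\end{equation}
In particular, $\rk B^-\ge\rk B_0$.

\begin{lemma}\label{lem:pos}
If $\rk B^-=\rk B_0$, then $\Pi^*q^+\equiv a$ for a positive form $a$.
\end{lemma}
\begin{proof}
We remove the $B^-$ component of the Cauchy data by a gauge transformation. By~\eqref{eq:inj} and equality of ranks, the operator $p_-K_\Sigma$ from $B_0|_\Sigma$ to $B^-$ is elliptic. Let $N$ be a parametrix, and put
\begin{equation}
Z=Y_0Np_-\rho E_1\Pi A,\qquad T=\Pi A-KZ .
\end{equation}
Both maps are admissible with range in $\EE'_+$. For $f\in\EE'$, Lemma~\ref{lem:Cauchy}(a,b) gives, modulo smooth sections,
\begin{equation}
p_-\rho E_1KZf=p_-\rho KE_0Zf= p_-K_\Sigma Np_-\rho E_1\Pi Af= p_-\rho E_1\Pi Af .
\end{equation}
Thus $p_-\rho E_1T$ has smooth values. With $U=p_+\rho E_1T$, we obtain
\begin{equation}
\Pi^*q^+\equiv(\Pi A)^*q=T^*q\equiv(U\cdot,p_+Cp_+U\cdot)_\Sigma ,
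\end{equation}
using Lemma~\ref{lem:split}(b), equation~\eqref{eq:null} and Lemma~\ref{lem:Cauchy}(c) in turn. On the positive definite bundle $B^+$, the operator $p_+Cp_+$ is formally hermitian with positive scalar principal symbol. The usual symbolic square root gives a pseudodifferential operator $H$ on $B^+$ for which $p_+Cp_+-H^\dagger H$ is smoothing. Take $a=(HU\cdot,HU\cdot)_\Sigma$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:gauge}}

\emph{Sufficiency.} Take $a$ from Lemma~\ref{lem:pos}. By Lemma~\ref{lem:split}(b), $a\in\Fc^+$ and $a-a^t\equiv\Pi^*q$. Applying Theorem~\ref{thm:exact} to $\Pi^*q$, we obtain a pure positive form $w$ with
\begin{equation}
w\equiv\Pi^*q^+,\qquad w-w^t=\Pi^*q .
\end{equation}
By Lemma~\ref{lem:Pi}, $w$ vanishes if either argument lies in $D_1\DD(B_1)$, $K\DD(B_0)$ or $(1-\Pi)\DD(B_1)$. It already defines the state on the observables. To extend this to a covariance, put
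\begin{equation}
\lambda_0=\tfrac12L_1^*\big(q+q^++(q^+)^t\big),\qquad\lambda=w+\lambda_0-\Pi^*\lambda_0 .
\end{equation}
The form $\lambda_0$ is hermitian, vanishes on $D_1\DD(B_1)$, and obeys $\lambda_0-\lambda_0^t=q$. Moreover, Lemma~\ref{lem:split}(b) gives $\lambda_0\equiv L_1^*q^+\equiv(L_1A)^*q=q^+$.

It follows that $\lambda$ obeys H1 and that $\lambda\equiv q^+$, whence H4 holds by Lemma~\ref{lem:split}(c). In particular, $\Lambda$ maps test sections to smooth sections. On $\Zc\times\Zc$ we have $\Pi^*\lambda_0=L_1^*\lambda_0=\lambda_0$, so $\lambda=w$ there. This proves H3.

For H2, let $u=\Lambda Kg$. Then $(f,u)=w(f,Kg)=0$ for all $f\in\Zc$. For arbitrary $f\in\DD(B_1)$, the section $f-GK^\dagger f$ lies in $\Oc$, so $(f,u)=(GK^\dagger f,u)$. Thus $u=K\xi$ with $\xi=G^\dagger u$, which is smooth because $G$ is admissible. Since $u$ also annihilates $K\DD(B_0)\subset\Zc$, we have $D_0\xi=K^\dagger u=0$.

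Lastly, $\Pi\DD(B_1)\subset\Oc+K\DD(B_0)$, so every test section differs from an element of $\Oc$ by a null vector of $w+w^t$. Restriction to $\Oc$ does not change the Hilbert space of $w+w^t$, and the state is pure.

\emph{Necessity.} Suppose that $\lambda$ is a Hadamard covariance and that $\rk B^->\rk B_0$ at $x\in\Sigma$. Fix a nonzero $k\in T^*_x\Sigma$. By counting dimensions, $\ker\sigma_{K^\dagger}(x,\hat k)$ contains a vector $e$ with $(e,e)<0$. The operator $(K^\dagger)_\Sigma$ has surjective principal symbol, and hence a right parametrix $N'$. Put
\begin{equation}
\pi=1-N'(K^\dagger)_\Sigma,\qquad T=Y_1\pi .
\end{equation}
For $\phi\in\EE'(B_1|_\Sigma)$, the solution $E_0K^\dagger T\phi=K^\dagger E_1T\phi$ has smooth restriction to $\Sigma$. By Lemma~\ref{lem:Cauchy}(a) its normal derivative there is also smooth, so the solution is smooth. Consequently $(\Pi-L_1)T$ has smooth values. As $\lambda\equiv q^+$ and $\Pi T$ has range in $\EE'_+$,
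\begin{equation}
(\Pi T)^*\lambda\equiv(\Pi T)^*q\equiv T^*q\equiv(\cdot,\pi^\dagger C\pi\,\cdot)_\Sigma .
\end{equation}
The left-hand side is positive, because $\Pi$ maps test sections into $\Zc$. Testing on rapidly oscillating sections shows that the principal symbol of $\pi^\dagger C\pi$ defines a positive form on each fibre. But its value on $e$ at $(x,k)$ is $2|k|(e,e)<0$. Hence $\rk B^-=\rk B_0$ on $\Sigma$, and the signature is constant on each component of $M$. \qed

\section{An application to measurement schemes}\label{sec:measure}

Domination also shows that the Hadamard states form a face of the convex set of all states.

\begin{thm}\label{thm:face}
Let $\omega$ be a $\Vc^+$-Hadamard state of a decomposable bosonic or fermionic RFHGHO. If $\omega'$ is a state and there is a constant $c$ with $\omega'(F^*F)\le c\,\omega(F^*F)$ for all $F$ in the field algebra, then $\omega'$ is $\Vc^+$-Hadamard.
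\end{thm}
\begin{proof}
Apply $|\omega'(F)|^2\le c\,\omega(F^*F)$ to $F=\Phi(f_1)\cdots\Phi(f_l)$. This shows that the $l$-point functions of $\omega'$ are separately continuous, so they are distributions by the kernel theorem. The two-point forms obey $0\le w'\le cw$. Lemma~\ref{lem:dom}(b) gives $w'\in\Fc^+$, and Lemma~\ref{lem:split}(c) completes the proof.
\end{proof}

Consider now the setting of Theorem~6.1 in~\cite{F}. The system and probe have bosonic algebras $\Yf(P)$ and $\Yf(Q)$, where $P$ and $Q$ are decomposable with respect to cones obeying $\Vc_P^+\cap\Vc_Q^-=\emptyset$. The coupled RFHGHO agrees with $P\oplus Q$ outside a temporally compact set. It is decomposable with respect to cones that agree with $\Vc_P^\pm\cup\Vc_Q^\pm$ outside that set. Let $\Theta$ be the scattering automorphism, and let $\omega$ and $\sigma$ be Hadamard states of the system and probe. The cited theorem says that the nonselective update
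\begin{equation}
\omega^{\rm n.s.}(F)=(\omega\otimes\sigma)(\Theta(F\otimes1))
\end{equation}
is $\Vc_P^+$-Hadamard.

A selective measurement conditions on an effect of the probe. To include bounded functions of the fields, take any representation $\pi$ of $\Yf(P)\otimes\Yf(Q)$ on a dense invariant domain that contains a unit vector $\Omega$ inducing $\Theta^*(\omega\otimes\sigma)$. By an \emph{effect} we mean any operator $0\le\mathsf B\le1$ that commutes weakly with the system:
\begin{equation}\label{eq:weak}
\langle\mathsf B\psi,\pi(F\otimes1)\varphi\rangle=\langle\pi(F^*\otimes1)\psi,\mathsf B\varphi\rangle
\end{equation}
for all $F\in\Yf(P)$ and all $\psi,\varphi$ in the domain. For quasifree preparations, in the GNS representation, this includes every effect in the von Neumann algebra generated by the Weyl operators of the probe. Sharp spectral projections of smeared probe fields are examples. If the outcome has probability $p=\langle\Omega,\mathsf B\Omega\rangle>0$, the update rule of~\cite{FV} reads
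\begin{equation}
\omega_{\mathsf B}(F)=p^{-1}\langle\mathsf B\Omega,\pi(F\otimes1)\Omega\rangle .
\end{equation}

\begin{cor}\label{cor:selective}
For every effect with $p>0$, the selective update $\omega_{\mathsf B}$ is a $\Vc_P^+$-Hadamard state.
\end{cor}
\begin{proof}
Put $\psi=\pi(F\otimes1)\Omega$. By~\eqref{eq:weak}, $p\,\omega_{\mathsf B}(F^*F)=\langle\psi,\mathsf B\psi\rangle$, which lies between $0$ and $\|\psi\|^2=\omega^{\rm n.s.}(F^*F)$. Now apply Theorem~\ref{thm:face}.
\end{proof}

\section{Examples: linearised Yang--Mills theory and gravity}\label{sec:examples}

Both theories are standard examples of gauge systems~\cite{HS,GW,FH}. We recall their form in our conventions and check the two further hypotheses of Theorem~\ref{thm:gauge}.

\paragraph{Yang--Mills theory}
Take any principal bundle over $M$ whose Lie algebra $\mathfrak g$ has a positive definite Ad-invariant inner product. Fix a smooth connection, with covariant derivative $\nabla$ and curvature $F$, solving $\nabla^\mu F_{\mu\nu}=0$. Let $B_0$ be the complexified adjoint bundle, and let $B_1=T^*M\otimes B_0$, with fibre metric $-g^{\mu\nu}(u_\mu,v_\nu)$. Then
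\begin{equation}
K\xi=\nabla\xi,\qquad K^\dagger u=\nabla^\mu u_\mu,\qquad(Pu)_\nu=\nabla^\mu(\nabla_\mu u_\nu-\nabla_\nu u_\mu)+[u^\mu,F_{\mu\nu}] .
\end{equation}
The background equation gives $PK=0$, and both $D_j$ equal $\nabla^\mu\nabla_\mu$ up to terms of order zero. The symbol of $K$ is proportional to $\xi\mapsto k\otimes\xi$, and~\eqref{eq:prolong} holds with $W=B_0$ and $S,S',S''$ the identity. The negative directions of $B_1$ are the time components, of which there are $\dim\mathfrak g=\rk B_0$.

\paragraph{Gravity}
Let $n\ge3$ and suppose that $\mathrm{Ric}=cg$ for a constant $c$. Let $B_0$ and $B_1$ be the complexified bundles of covectors and symmetric $2$-tensors, with fibre metrics
\begin{equation}
(\xi,\zeta)=-2\overline{\xi}{}^\mu\zeta_\mu,\qquad(u,v)=\overline u^{\mu\nu}v_{\mu\nu}-\tfrac12\tr\overline u\,\tr v .
\end{equation}
Then
\begin{equation}
(K\xi)_{\mu\nu}=\nabla_\mu\xi_\nu+\nabla_\nu\xi_\mu,\qquad(K^\dagger u)_\nu=\nabla^\mu u_{\mu\nu}-\tfrac12\nabla_\nu\tr u .
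\end{equation}
Let $P$ be the linearisation of $\mathrm{Ric}-cg$, normalised so that $P=\nabla^\mu\nabla_\mu-KK^\dagger$ up to terms of order zero. It is formally hermitian for the given fibre metric and obeys $PK=0$. Both $D_j$ are normally hyperbolic.

The symbol of $K$ is proportional to the symmetrised product with $k$, which is injective. For~\eqref{eq:prolong} we use Killing transport. Put $S\xi=(\xi_\nu,\psi_{\mu\nu})$ with $\psi_{\mu\nu}=\nabla_{[\mu}\xi_{\nu]}$, and let $S'$ be the projection onto the first component. Commuting derivatives gives
\begin{equation}
\nabla_\mu\xi_\nu-\psi_{\mu\nu}=\tfrac12(K\xi)_{\mu\nu},\qquad\nabla_\alpha\psi_{\mu\nu}+(\mathcal R\xi)_{\alpha\mu\nu}=\nabla_{[\mu}(K\xi)_{\nu]\alpha},
\end{equation}
where $\mathcal R$ is a bundle map formed from the Riemann tensor. The left-hand sides define a connection on $W=B_0\oplus\Lambda^2B_0$, and the right-hand sides define $S''$.

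On trace-free tensors the fibre metric has $n-1$ negative directions, namely the components $u_{0i}$ in an orthonormal frame. The pure trace direction is orthogonal to the trace-free tensors and has $(g,g)=n-n^2/2<0$. The total is $n=\rk B_0$.

Theorem~\ref{thm:gauge} now gives the following.

\begin{thm}\label{thm:examples}
Each of the following theories has a Hadamard covariance that defines a pure quasifree state on its algebra of gauge-invariant observables:
\begin{enumerate}[(a)]
\item Yang--Mills theory linearised about any smooth solution, on any principal bundle as above over any globally hyperbolic spacetime;
\item linearised gravity on any globally hyperbolic Einstein spacetime of dimension $n\ge3$, with any cosmological constant.
\end{enumerate}
\end{thm}

\section{Conclusion}\label{sec:conc}

We have given necessary and sufficient conditions for the existence of Hadamard states for all decomposable RFHGHOs, bosonic and fermionic, and for gauge systems of finite type. In each case, positivity modulo smooth kernels is the only obstruction.

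Some questions remain. Inequality~\eqref{eq:Garding} concerns all test sections at once, and we have not shown that it suffices to check it on small regions separately. Our states depend on several choices and need not respect the symmetries of the background. Finally, we have not treated reducible gauge theories, or the ghost two-point functions required in a BRST formulation.

\appendix

\section{Proof of Lemma~\ref{lem:G}}\label{app:G}

More general solution operators of this kind are constructed in~\cite{IMOT}. The version needed here has an elementary proof.

\emph{Step 1: a cube.} Let $I'\subset I$ be open boxes in $\RR^n$, and let $a_1,\dots,a_n$ be smooth matrix-valued functions on $I$. We claim that there are continuous linear maps $H_j$ and $F$ on $C_0^\infty(I;\CC^r)$ with
\begin{equation}\label{eq:cube}
1=\sum_j(\partial_j+a_j)H_j+F,
\end{equation}
where $F$ has finite rank and takes values supported in $I'$.

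For $n=0$, take $F=1$. For $n\ge1$, solve a linear differential equation in $x_1$ to find a frame in which $a_1=0$. Write $\langle\phi\rangle=\int\phi\,\dd x_1$, and choose $\beta(x_1)$ of unit integral, compactly supported in the first factor of $I'$. The claim in dimension $n-1$, applied to the matrices $\tilde a_j=\langle\beta a_j\rangle$, gives
\begin{equation}
\langle\phi\rangle=\sum_{j\ge2}(\partial_j+\tilde a_j)\tilde H_j\langle\phi\rangle+\tilde F\langle\phi\rangle .
\end{equation}
Set $H_j\phi=\beta\tilde H_j\langle\phi\rangle$ for $j\ge2$, and $F\phi=\beta\tilde F\langle\phi\rangle$. Then $\phi-\sum_{j\ge2}(\partial_j+a_j)H_j\phi-F\phi$ has vanishing $x_1$-integral. Let $H_1\phi$ be its compactly supported primitive in $x_1$. This proves~\eqref{eq:cube}.

\emph{Step 2: a connection.} Give $W$ and $T^*M$ auxiliary positive definite metrics, and let $\delta=(\nabla^W)^\dagger$. In a coordinate box and suitable frames, $\delta$ has the form $(g_j)\mapsto\sum_j(\partial_j+a_j)g_j$.

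Fix one box in each component of $M$, together with a decomposition~\eqref{eq:cube} on it. Any other box $I$ is joined to one of these by a finite chain of overlapping boxes. Apply Step~1 successively along the chain, each time to the remainder from the previous box, and with $I'$ inside the next box. This gives $1=\delta H_I+F_I$ on sections compactly supported in $I$, where $F_I$ takes values in a finite-dimensional space independent of $I$. Summing with a locally finite partition of unity, we obtain $1=\delta H_W+F_W$ on $\DD(W)$. Both maps are continuous and preserve compactness of supports, and $F_W$ has finite rank.

\emph{Step 3: the operator $K^\dagger$.} The adjoints of~\eqref{eq:prolong} are $S^\dagger S'^\dagger=1$ and $S^\dagger\delta=K^\dagger S''^\dagger$. Hence
\begin{equation}
1=K^\dagger H_0+F_0,\qquad H_0=S''^\dagger H_WS'^\dagger,\qquad F_0=S^\dagger F_WS'^\dagger .
\end{equation}
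This identity shows that $F_0$ maps $K^\dagger\DD(B_1)$ into itself. On the finite-dimensional range of $F_0$, choose a linear map $H'$ into $\DD(B_1)$ such that $K^\dagger H'\phi=\phi$ whenever $\phi$ also lies in $K^\dagger\DD(B_1)$. Then $G_1=H_0+H'F_0$ is continuous, and $K^\dagger G_1$ is the identity on $K^\dagger\DD(B_1)$.

\emph{Step 4: preservation of frequency.} The principal symbol of $K^\dagger$ is surjective, so $K^\dagger$ has a pseudodifferential right parametrix $G_0$. The remainder $R_0=1-K^\dagger G_0$ maps $\EE'$ continuously into $\DD$, and maps $K^\dagger\DD(B_1)$ into itself. Therefore $G_2=G_0+G_1R_0$ obeys $K^\dagger G_2K^\dagger=K^\dagger$. It preserves frequency, being the sum of a pseudodifferential operator and an admissible map with smooth values. Take $G=\frac12(G_2+\overline{G_2})$. \qed

\section{Proof of Lemma~\ref{lem:Cauchy}}\label{app:Cauchy}

The Cauchy problem for $D$ is well posed for smooth data, with finite propagation speed~\cite{BGP}, and hence for distributional data by duality. In particular, $\rho E$ is admissible.

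Write the metric as $\beta^2\dd t^2-h_t$, and trivialise $B$ along the curves of constant position in $\Sigma$. Then $\beta^2D=\partial_t^2+a_1\partial_t+a_2$. Here $a_1$ has order zero, and $a_2$ is a family of second order operators on $\Sigma$ with scalar principal symbol $\epsilon^2$, where $\epsilon=\beta|k|_{h_t}$.

There are smooth families $b_\pm(t)$ of pseudodifferential operators on $\Sigma$, with principal symbols $\pm\epsilon$, for which $b_\pm^2+\ii\,\partial_tb_\pm+\ii a_1b_\pm-a_2$ is smoothing. Indeed, an error of order $1-l$ is reduced by one order on adding to $b_\pm$ a term of order $-l$, whose symbol is the error symbol divided by $\mp2\epsilon$. One then sums asymptotically. Thus
\begin{equation}
\beta^2D=(\partial_t+a_1-\ii b_\pm)(\partial_t+\ii b_\pm)+r_\pm(t),
\end{equation}
with $r_\pm$ smooth families of smoothing operators.

Let $f\in\EE'_\pm$ and $u=Ef$, so that $\WF(u)\subset\Nc^\pm$. This set contains no multiple of $\dd t$. Therefore $u$ is a smooth function of $t$ with distributional values, and $r_\pm u$ is smooth. For the same reason, the families $b_\pm$ act on $u$ microlocally as pseudodifferential operators on $M$ (Theorem~18.1.35 of~\cite{H3}). So $v=(\partial_t+\ii b_\pm)u$ has wavefront set in $\Nc^\pm$, and $(\partial_t+a_1-\ii b_\pm)v$ is smooth. The latter operator has principal symbol $\mp2\ii\epsilon\ne0$ on $\Nc^\pm$. We conclude that
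\begin{equation}\label{eq:firstorder}
(\partial_t+\ii b_\pm)Ef\ \text{is smooth for}\ f\in\EE'_\pm .
\end{equation}
From now on, all operators on $\Sigma$ are evaluated at $t=0$.

(a) Write $Q=Q_0\partial_t+Q_1$, where $Q_1$ contains no time derivative. By~\eqref{eq:firstorder}, the operator $Q_\Sigma=-\ii Q_0b_++Q_1$ has the stated properties.

(b) Given $\phi\in\EE'(B|_\Sigma)$, let $u$ solve $Du=0$ with $\rho u=0$ and $\rho\,\partial_tu=-\ii(b_+-b_-)\phi$. Then $u=Eg$ with $g=[D,\chi]u$, and $\phi\mapsto g$ is admissible. Put $Y\phi=Ag$. Since $\rho E\Ab g=-\rho EAg$, equation~\eqref{eq:firstorder} gives
\begin{equation}
\rho\,\partial_tu=-\ii(b_+-b_-)\rho EAg
\end{equation}
modulo a smooth section. As $b_+-b_-$ is elliptic, $\rho EY\phi-\phi$ is smooth.

(c) Let $\nabla$ be the unique connection for which $D-\nabla^\mu\nabla_\mu$ has order zero~\cite{BGP}. It preserves the fibre metric because $D=D^\dagger$. With $\mathbf n$ the future unit normal to $\Sigma$ and $Q=\ii\nabla_{\mathbf n}$, Green's formula reads
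\begin{equation}
q(f,h)=(\rho Ef,\rho QEh)_\Sigma+(\rho QEf,\rho Eh)_\Sigma .
\end{equation}
The principal symbol of $Q_\Sigma$ is $\hat k(\mathbf n)\,\id=|k|\,\id$. By (a), the map $\rho QET-Q_\Sigma\rho ET$ has smooth values, so $C=Q_\Sigma+Q_\Sigma^\dagger$ is as required. \qed

\end{document}
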